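\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\begin{document}

\title[Bounded eigenfunctions for waveguides and block Jacobi operators]
{Bounded Eigenfunctions and a Carleson-type Maximal Inequality for Waveguides and Block Jacobi Operators with Square Summable Perturbations}
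\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, at almost every energy, all subexponential solutions of the Schr\"odinger equation on a cylinder with a square integrable potential are bounded. The same holds for square summable perturbations of arbitrary periodic block Jacobi operators. Any finite number of channels may be open, and closed channels are allowed. We also obtain almost everywhere amplitude asymptotics for matrix orthogonal polynomials in the Szeg\H{o} class.

These results follow from a Carleson-type maximal inequality for products of $J$-unitary matrices that depend analytically and monotonically, but otherwise arbitrarily, on the energy.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The problem treated here originates with the scalar equation $-u''+Vu=Eu$ on $(0,\infty)$, with $V$ real, so we first recall two results about it.

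\begin{theorem}[\cite{CK01}, \cite{DK99}]\label{t1.1}
${}$\\
$(i)$ If $V\in L^p$, $1\le p<2$, then all solutions are bounded for a.e.\ $E>0$.\\
$(ii)$ If $V\in L^2$, then $[0,\infty)$ is an essential support of the absolutely continuous spectrum.
\end{theorem}

Part $(i)$, due to Christ and Kiselev, followed results for power decaying potentials in \cite{CK98}, \cite{Re98}. Part $(ii)$, due to Deift and Killip, rests on a sum rule and does not give bounded solutions. The endpoint $p=2$ of $(i)$ is a nonlinear analog of Carleson's theorem \cite{Ca66}. Muscalu, Tao, and Thiele showed that the multilinear expansions used for $(i)$ break down there \cite{MTT03a}, and they proved the endpoint estimate in a Cantor group model \cite{MTT03}. Bessonov and Denisov \cite{BD21} related the corresponding question for orthogonal polynomials to the location of their zeros. Poltoratski \cite{Po24} addresses the scalar Dirac system through the motion of its resonances. Recently, Denisov \cite{De26} showed that the normalized transfer matrices need not converge for square summable data, and he proposed a weaker form of the conjecture.

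For operators with several channels, there are versions of $(ii)$ for matrix potentials and for block Jacobi matrices \cite{MV04}, \cite{DKS10}. We know of no multichannel version of $(i)$ with $p=2$. Three new difficulties arise. The open channels are coupled by noncommuting matrices, their velocities differ and may coincide, and the closed channels produce exponentially growing solutions. Eliminating the closed channels leaves a system whose coefficients depend on the energy in a nonlocal and nonexplicit way. The purpose of this paper is to settle the multichannel problem.

We begin with waveguides. Let $A$ be self-adjoint and bounded from below in a separable Hilbert space $\cH$, with compact resolvent. Let $V(t)$, $t>0$, be a strongly measurable family of bounded self-adjoint operators such that
\begin{equation}\label{1.1}
v_n=\int_n^{n+1}\|V(t)\|\,dt,\qquad \sum_n v_n^2<\infty .
\end{equation}
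The main example is $-\Delta+V$ on $(0,\infty)\times M$, where $M$ is a compact manifold or a bounded domain and $V\in L^2((0,\infty);L^\infty(M))$. A \emph{solution} of
\begin{equation}\label{1.2}
-u''+(A+V(t))u=Eu
\end{equation}
is a $C^1$ function with values in $\cH$ that satisfies \eqref{1.2} in distributions when paired with each eigenvector of $A$. It is \emph{subexponential} if $\|u(t)\|+\|u'(t)\|=O(e^{\gamma t})$ as $t\to\infty$ for all $\gamma>0$. We write $P$ for the spectral projection of $A$ onto $(-\infty,E)$, and $k=(E-A)^{1/2}|_{P\cH}$.

\begin{theorem}\label{t1.2}
Assume \eqref{1.1}. Then the following holds for a.e.\ $E\in\R$.\\
$(i)$ Every subexponential solution $u$ on a half-line is bounded as $t\to\infty$, and so is $u'$. Moreover, $(I-P)u$ and $(I-P)u'$ tend to zero, and
\[
\lim_{t\to\infty}\big(\|k^{1/2}Pu(t)\|^2+\|k^{-1/2}Pu'(t)\|^2\big)
\]
exists. The limit vanishes only if $u$ decays exponentially.\\
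$(ii)$ On a sufficiently remote half-line, the subexponential solutions modulo the exponentially decaying ones form a space of dimension $2\operatorname{rank}P$.
\end{theorem}

Next, consider the block Jacobi equation
\begin{equation}\label{1.3}
A_nu_{n+1}+B_nu_n+A_{n-1}^*u_{n-1}=Eu_n,\qquad u_n\in\C^m,\quad n\ge1,
\end{equation}
with $A_n$ invertible and $B_n=B_n^*$. This includes discrete Schr\"odinger operators on strips and scalar operators with hopping of finite range.

\begin{theorem}\label{t1.3}
Let $A_n^0$, $B_n^0$ be periodic coefficients of the same kind, and suppose
\[
\sum_n\big(\|A_n-A_n^0\|^2+\|B_n-B_n^0\|^2\big)<\infty .
\]
Let $2r(E)$ be the number of Floquet multipliers of modulus one of the periodic equation, counted with multiplicity. For a.e.\ $E\in\R$, the solution space of \eqref{1.3} is a direct sum of three subspaces of dimensions $m-r$, $2r$, $m-r$. For their nonzero elements, $\|u_n\|+\|u_{n+1}\|$ respectively decays exponentially, stays between two positive constants, and grows exponentially.
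\end{theorem}

\begin{theorem}\label{t1.4}
Let $d\mu=W\frac{d\theta}{2\pi}+d\mu_{\rm s}$ be a positive $m\times m$ matrix measure on the unit circle with total mass $I$ and $\log\det W\in L^1$. Then its left orthonormal polynomials satisfy $\varphi_n(\zeta)^*\varphi_n(\zeta)\to W(\zeta)^{-1}$ for a.e.\ $\zeta$ on the circle.
\end{theorem}

All three results come from one inequality. Put $J=\diag(I_r,-I_r)$, and write $2r\times2r$ matrices in blocks as $G=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. For an interval of integers $\om=[p,q)$, let $G_\om=G_pG_{p+1}\cdots G_{q-1}$, with blocks $a_\om,b_\om,c_\om,d_\om$.

\begin{theorem}\label{t1.5}
Let $G_n$, $n\in\Z$, be analytic in the disc $|z-x_0|<\delta_0$, where $x_0\in\R$. Suppose that on this disc
\[
\|G_n(z)\|\le C_*,\qquad G_n(\bar z)^*JG_n(z)=J,\qquad \|b_n(z)\|+\|c_n(z)\|\le v_n,
\]
and that $-iG_n(x_0)^*JG_n'(x_0)\ge\kappa I$ for some $\kappa>0$. Then there are an open interval $I_0\ni x_0$ and a constant $C$, depending only on $r,\delta_0,C_*,\kappa$ apart from the position of $I_0$, such that
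\begin{equation}\label{1.4}
\Big|\Big\{x\in I_0:\ \sup_\om\|b_\om(x)\|>\la\Big\}\Big|\le\frac C{\la^2}\sum_nv_n^2,\qquad 0<\la\le1 .
\end{equation}
\end{theorem}

The diagonal blocks of $G_n$ need not converge or commute. We make no claim about phases, which need not converge by \cite{De26}, or about the amplitudes in individual open channels.

Several ingredients of the proof have earlier origins. Sorting scales by the size of a local coefficient, and discarding an exceptional set for each size, is Carleson's scheme \cite{Ca66}. The separation of tiles follows \cite{Fe73}, \cite{LT00}, and a monotone nonlinear energy was used in \cite{MTT03}. We work with a pair of half-lattice Schur matrices attached to each site and with their Riccati equations, as developed for matrix CMV operators in \cite{CGZ07}. Inequality \eqref{2.6} is a matrix form of the entropy formula of \cite{BD21}. Our substitute for a local Fourier coefficient is a harmonic function that measures the failure of the reflectionless condition familiar from \cite{Re11}. Its Bessel inequality is proved by cutting the lattice along a Brownian path in the energy plane.

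Section \ref{s2} develops the Schur matrices and the entropy. Section \ref{s3} contains the proof of Theorem \ref{t1.5}. Section \ref{s4} eliminates the closed channels and proves Theorems \ref{t1.2}--\ref{t1.4}. Appendix \ref{sA} lists the facts about harmonic functions that we use.

\section{Schur Matrices and Entropy for Monotone Products}\label{s2}

Throughout, $z=x+iy$ and $D_+=\{|z|<1,\ y>0\}$. Under the assumptions of Theorem \ref{t1.5}, Cauchy's estimates give, near $x_0$ and uniformly in $n$,
\[
J-G_n^*JG_n=2y\big({-i}G_n^*JG_n'\big)(x_0)+O(|y|\,|z-x_0|).
\]
The same formula holds for $J-G_nJG_n^*$ with $-iG_n'JG_n^*$ in place of $-iG_n^*JG_n'$. On the real axis this matrix equals $G_nJ(-iG_n^*JG_n')JG_n^*$, so it is also uniformly positive at $x_0$.

After an affine change of $z$ and a change of constants, we therefore have $(i)$ and $(ii)$ below. By monotone convergence it suffices to prove \eqref{1.4} for intervals $\om$ inside a fixed finite set, with constants independent of that set. Also, \eqref{1.4} is trivial unless $\sum v_n^2$ is small. This justifies $(iii)$.

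\begin{hypothesis}\label{h2.1}
$(i)$ The $G_n$ are analytic for $|z|<2$, where $\|G_n\|\le C_*$, $G_n(\bar z)^*JG_n(z)=J$, and $\|b_n\|+\|c_n\|\le v_n$.\\
$(ii)$ On $\overline{D_+}$, both $J-G_n^*JG_n$ and $J-G_nJG_n^*$ are at least $\kappa yI$, where $0<\kappa<1$.\\
$(iii)$ For all but finitely many $n$, $G_n=\diag(e^{iz}I,e^{-iz}I)$ and $v_n=0$. The number $\cE=\sum v_n^2$ is small in terms of $r,C_*,\kappa$.
\end{hypothesis}

We assume Hypothesis \ref{h2.1} in Sections \ref{s2} and \ref{s3}. The constants $C,c,C_j$, and those implicit in $\lesssim$, depend only on $r,C_*,\kappa$.

On $\overline{D_+}$, each $G=G_\om$ satisfies $G^*JG\le J$ and $GJG^*\le J$. The lower right blocks give $d^*d\ge I+b^*b$ and $dd^*\ge I+cc^*$. Testing on the vectors $(\xi,-d^{-1}c\xi)$ bounds $a-bd^{-1}c$. Thus
\begin{equation}\label{2.1}
\|d^{-1}\|\le1,\quad \|bd^{-1}\|<1,\quad\|d^{-1}c\|<1,\quad\|a-bd^{-1}c\|\le1 .
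\end{equation}
The map $\Phi(Z)=(aZ+b)(cZ+d)^{-1}$ sends the open unit ball into itself, so Schwarz's lemma gives
\begin{equation}\label{2.2}
\|\Phi(Z)-\Phi(0)\|\le2\|Z\| .
\end{equation}
For real $z$ one also has $d^*d=I+b^*b$, $\|a^{-1}\|\le1$, and $a^{-1}b=(d^{-1}c)^*$.

A \emph{cut} of $\om=[p,q)$ is an integer $n$ with $p\le n\le q$. We define
\begin{gather*}
f_n^\om=b_{[n,q)}d_{[n,q)}^{-1},\qquad g_n^\om=d_{[p,n)}^{-1}c_{[p,n)},\qquad R_n^\om=f_n^\om+(g_n^\om)^*,\\
\phi_\om=\log|\det d_\om|-\sum_{n\in\om}\log|\det d_n|,\qquad \cE_\om=\sum_{n\in\om}v_n^2 .
\end{gather*}
These quantities do not change when block diagonal factors are appended at the ends of $\om$. Hence they make sense for infinite intervals. For $\om=\Z$ we omit the label $\om$.

The Schur matrices $f_n^\om,g_n^\om$ are analytic on $\overline{D_+}$. Therefore $R_n^\om$ is harmonic, and
\begin{equation}\label{2.3}
\partial_zR_n^\om=(f_n^\om)',\qquad \partial_{\bar z}R_n^\om=\big((g_n^\om)'\big)^* .
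\end{equation}
Transposing the factors and reversing their order preserves Hypothesis \ref{h2.1} and interchanges the roles of $f$ and $g$. Finally, multiplying out the blocks gives
\begin{equation}\label{2.4}
d_\om=d_{[p,n)}\big(I+g_n^\om f_n^\om\big)d_{[n,q)} .
\end{equation}

Let $h_z$ denote harmonic measure for $D_+$.

\begin{lemma}\label{l2.2}
If $C_0$ is large enough, the \emph{entropy} $e_\om=\phi_\om+C_0\cE_\om$ is harmonic in $D_+$, is continuous on $\overline{D_+}$, and satisfies
\begin{gather}
e_\om=e_{[p,n)}+e_{[n,q)}+\log|\det(I+g_n^\om f_n^\om)|,\label{2.5}\\
\cE_\om+cy\sum_{n}\big(\|f_n^\om\|^2+\|g_n^\om\|^2\big)\le e_\om\le C\cE_\om/y,\label{2.6}\\
\|d_\om\|\le\exp(e_\om+C|\om|y),\label{2.7}\\
\|R_n^\om(z)\|\le\int\|R_n^\om\|\,dh_z\le Ce_\om(z)^{1/2},\qquad |z|\le\tfrac12 .\label{2.8}
\end{gather}
The sum in \eqref{2.6} runs over all cuts of $\om$.
\end{lemma}

\begin{proof}
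We may take $\om$ finite. Identity \eqref{2.5} follows from \eqref{2.4}, which also shows that
\begin{equation}\label{2.9}
\phi_\om=\sum_{n\in\om}\log\big|\det(I+d_n^{-1}c_nf_{n+1}^\om)\big| .
\end{equation}

Fix $n\in\om$, and write $f=f^\om_{n+1}$, $\tilde f=f_n^\om=(a_nf+b_n)(c_nf+d_n)^{-1}$, and $\Theta=J-G_n^*JG_n$. Then
\[
(c_nf+d_n)^*(I-\tilde f^*\tilde f)(c_nf+d_n)=I-f^*f+f^*\Theta_{11}f+2\Re(f^*\Theta_{12})+\Theta_{22}.
\]
Here $\Theta_{11},\Theta_{22}\ge\kappa y$. The block $\Theta_{12}$ vanishes on the real axis and has gradient $O(v_n)$, so it is $O(yv_n)$. The right-hand side is therefore at least $S-\theta f^*f$, where
\[
\theta=1-\kappa y/2,\qquad S=I+\Theta_{22}-Cyv_n^2=d_n^*d_n-b_n^*b_n-Cyv_n^2\ge I .
\]
Since $fS^{-1}f^*\le ff^*$,
\begin{align*}
\log\det(S-\theta f^*f)&\ge\log\det S+\log\det(I-\theta f^*f)\\
&\ge2\log|\det d_n|-Cv_n^2+\log\det(I-f^*f)+\tfrac12\kappa y\|f\|^2 .
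\end{align*}
We sum over $n\in\om$, using \eqref{2.9} and $f_q^\om=0$, and obtain
\[
2\phi_\om+C\cE_\om\ge-\log\det\big(I-(f_p^\om)^*f_p^\om\big)+\tfrac12\kappa y\sum_{n>p}\|f_n^\om\|^2 .
\]
Together with its transposed version, this gives the lower bound in \eqref{2.6}. Now \eqref{2.9} and the Cauchy--Schwarz inequality give $|\phi_\om|\lesssim(\cE_\om e_\om/y)^{1/2}$, and the upper bound follows.

The function $\log|\det d_n|$ is $O(v_n^2)$ on the real axis and has bounded gradient on $\overline{D_+}$. All singular values of $d_\om$ are at least one, so $\|d_\om\|\le|\det d_\om|$. This proves \eqref{2.7}.

On the real axis $b_\om=a_{[p,n)}R_n^\om d_{[n,q)}$. By \eqref{2.7},
\[
\|R_n^\om\|^2\le\min(4,\|b_\om\|^2)\lesssim\log(1+\|b_\om\|^2)\le2e_\om
\]
there. Thus the diameter contributes $O(e_\om(z)^{1/2})$ to the integral in \eqref{2.8}. On the semicircle, \eqref{2.6} gives $\|R_n^\om(w)\|\lesssim\cE_\om^{1/2}/\Im w$, while $dh_z(w)\lesssim\Im w\,|dw|$. Its contribution is $O(\cE_\om^{1/2})=O(e_\om(z)^{1/2})$.
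\end{proof}

\begin{lemma}\label{l2.3}
Let $\om'=[p,q)\subset\om$, and let $\om_-,\om_+$ be the parts of $\om$ to the left and to the right of $\om'$. On $\overline{D_+}$,
\begin{equation}\label{2.10}
\|f_n^\om-f_n^{\om'}\|\le2\|f_q^\om\|,\qquad\|g_n^\om-g_n^{\om'}\|\le2\|g_p^\om\|,\qquad p\le n\le q .
\end{equation}
At a point where $f_p^\om,g_p^\om,f_q^\om,g_q^\om$ all have norm at most $\delta\le1/4$,
\begin{equation}\label{2.11}
|e_\om-e_{\om_-}-e_{\om'}-e_{\om_+}|\le C\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
If $\Phi$ belongs to $G_{[n,q)}$, then $f_n^\om=\Phi(f_q^\om)$ and $f_n^{\om'}=\Phi(0)$. So \eqref{2.10} is \eqref{2.2} and its transpose. For \eqref{2.11}, apply \eqref{2.5} first at $p$ and then at $q$, and note that $\|g_q^{\om'}\|\le3\delta$.
\end{proof}

The last lemma of this section compares two cuts $n$ and $N$ at heights much smaller than $1/|N-n|$.

\begin{lemma}\label{l2.4}
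There is $c_0>0$ with the following property. Let $0<\la,\eta\le c_0$, $|x|\le10^{-2}$, and $0<y\le10^{-2}$. Suppose that at $z=x+iy$,
\[
e(z)\le\la^2,\qquad \|f_j(z)\|,\|g_j(z)\|\le\la\quad(j\in\Z).
\]
Let $w,w'\in D_+$ lie within $\eta y$ of $x$, and suppose that all $f_j,g_j$ have norm at most $2\la$ at $w$ and $w'$. If $|N-n|\le1/y$, then
\begin{align}
\|R_n(w)\|&\le C\|R_N(w)\|+C\eta\la,\label{2.12}\\
\|f_N(w)-f_N(w')\|&\le C\|f_n(w)-f_n(w')\|+C\eta\la .\label{2.13}
\end{align}
Estimate \eqref{2.13} also holds with $g$ in place of $f$.
\end{lemma}

\begin{proof}
Split a matrix into its block diagonal and off-diagonal parts, and set $|X|_\la=\|X^{\rm diag}\|+\la^{-1}\|X^{\rm off}\|$. This norm is submultiplicative.

Let $|\om|\le1/y$. By \eqref{2.11} and the positivity of the entropy, $e_\om(z)\lesssim\la^2$. Then \eqref{2.7}, \eqref{2.10}, and \eqref{2.1} give $|G_\om(z)|_\la\le C$. Moreover, $v_j^2\le\cE\le e(z)\le\la^2$, so $|G_j(\zeta)-G_j(z)|_\la\le C|\zeta-z|$ for $|\zeta|\le1$. Expanding $G_\om(\zeta)$ in these differences, we find
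\[
|G_\om(\zeta)|_\la\le C\sum_{\ell\ge0}\binom{|\om|}{\ell}(C|\zeta-z|)^\ell\le C,\qquad\zeta\in\C,\ |\zeta-x|\le y .
\]
By Cauchy's estimate, $|G_\om(\zeta)-G_\om(x)|_\la\lesssim\eta$ for $|\zeta-x|\le\eta y$.

Let $\Phi_\zeta$ be the map associated with $G_\om(\zeta)$. For such $\zeta$, for $\|Z\|\le2\la$, and for $c_0$ small, we get $\|\Phi_\zeta(Z)-\Phi_x(Z)\|\lesssim\eta\la$. At the real point $x$, the blocks $a_\om^{\pm1},d_\om^{\pm1}$ are bounded and $b_\om,c_\om$ are $O(\la)$. Hence the identity
\[
\Phi_x(Z)-\Phi_x(Z')=\big(a_\om-\Phi_x(Z')c_\om\big)(Z-Z')(c_\om Z+d_\om)^{-1}
\]
shows that $\Phi_x$ is uniformly bi-Lipschitz on $\|Z\|\le2\la$.

Now take $\om=[p,q)$ with $\{p,q\}=\{n,N\}$. Then
\[
f_p(w)=\Phi_w(f_q(w)),\qquad-g_p(w)^*=\Phi_{\bar w}\big({-g_q(w)^*}\big).
\]
For the second identity, note that the row $(g_p,I)G_\om(w)$ is an invertible left multiple of $(g_q,I)$, take adjoints, and use $G_\om(w)^*=JG_\om(\bar w)^{-1}J$. Replacing $\Phi_w$ and $\Phi_{\bar w}$ by $\Phi_x$, and doing the same at $w'$, proves all the assertions.
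\end{proof}

\section{The Maximal Inequality}\label{s3}

Fix a small $\ve>0$. Let $\Delta(z)$ be the closed disc with center $z$ and radius $\frac12\Im z$, and put
\begin{gather*}
\cR=\{w:\ |\Re w|\le\tfrac1{20},\ 0<\Im w\le\tfrac1{20}\},\\
\cG=\{w\in\cR:\ e(\Re w+iy)\le\ve^2\text{ for }\Im w\le y\le\tfrac1{10}\}.
\end{gather*}
By \eqref{2.8}, $\|R_n\|\le C_1\ve$ on $\cG$ for all $n$. Let $\si_k=2^{-k}C_1\ve$. A \emph{tile of level} $k$ is a pair $(z,n)\in\cG\times\Z$ with $\|R_n(z)\|\ge\si_k$.

\begin{lemma}\label{l3.1}
There are constants $\Lambda,C_2$ such that the following holds with $K_k=C_24^k$. For each $k\ge0$ there is a countable family $\cT_k$ of tiles $(x_i+iy_i,n_i)$ of level $k$ with
\begin{equation}\label{3.1}
\sum_iy_i\lesssim\cE/\si_k^2 ,
\end{equation}
and such that every tile $(x+iy,n)$ of level $k$ satisfies, for some $i$,
\begin{equation}\label{3.2}
y\le2y_i,\qquad|x-x_i|\le2\Lambda y_i,\qquad|n-n_i|\le8K_k/y .
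\end{equation}
\end{lemma}

\begin{proof}
Write $\si=\si_k$ and $K=K_k$. The \emph{band} of a tile $(z,n)$ is $\{j\in\Z:|j-n|\le K/y\}$. Call two tiles \emph{separated} if
\[
|x-x'|>\Lambda\max(y,y')\quad\text{or}\quad|n-n'|>4K/\min(y,y').
\]
It suffices to prove \eqref{3.1} for finite, pairwise separated families. Indeed, choose tiles one after another, each separated from its predecessors and with at least half the supremum of the available heights. The process either stops, or the heights tend to zero by \eqref{3.1}. Hence every tile eventually becomes unavailable, and the tile chosen at that step satisfies \eqref{3.2}.

\emph{Step 1: removing an interval lowers the entropy.} By Harnack's inequality, $e\le C_H\ve^2$ on $\Delta(z)$ when $z\in\cG$. Let $(z,n)$ be a tile and $w\in\Delta(z)$. Let $\om$ be an interval that contains the band of the tile and has $e_\om(w)\le2C_H\ve^2$. We claim that the band contains a nonempty interval $\om'$ for which
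\begin{equation}\label{3.3}
e_{\om_-}(w)+e_{\om_+}(w)\le e_\om(w)-c\si^2 .
\end{equation}
By \eqref{2.6}, the numbers
\[
\|f_j(z)\|^2+\|g_j(z)\|^2+\|f_j^\om(w)\|^2+\|g_j^\om(w)\|^2
\]
have sum $O(\ve^2/y)$ over the band. So the band contains $p\le n<q$ at which they are at most $\delta^2=C\ve^2/K\lesssim\si^2/C_2$. Put $\om'=[p,q)$. If $C_2$ is large, \eqref{2.10} gives $\|R_n^{\om'}(z)\|\ge\si-4\delta\ge\si/2$. By \eqref{2.8} and Harnack's inequality, $e_{\om'}(w)\gtrsim\si^2$. Now \eqref{2.11} yields \eqref{3.3}, again for $C_2$ large.

\emph{Step 2: a Brownian path.} Take a finite separated family $(z_i,n_i)$. Run Brownian motion from the point $\sqrt{-1}/2$ until it leaves $D_+$. A tile is \emph{visited} if the path meets $\Delta(z_i)$. Two tiles \emph{conflict} if their bands intersect.

Along the path we maintain a finite collection $\mathcal W$ of disjoint, nonadjacent intervals, initially $\{\Z\}$, and we set $H=\sum_{\om\in\mathcal W}e_\om$. When a tile is first visited, at the point $w$, we apply the first of the following rules that is applicable. Simultaneous visits are treated in a fixed order.
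\begin{enumerate}
\item If $H(w)\ge2C_H\ve^2$, reset $\mathcal W$ to $\{\Z\}$.
\item If the tile conflicts with no previously visited tile, its band lies in one interval $\om\in\mathcal W$. Replace $\om$ by the intervals $\om_-,\om_+$ from Step 1.
\item Otherwise, do nothing.
\end{enumerate}
The assertion in rule 2 holds because only subsets of earlier bands have been removed.

Rules 1 and 2 each lower $H(w)$ by at least $c\si^2$. Between visits, $H$ is a fixed bounded nonnegative harmonic function, so it is a martingale along the path. By optional stopping and \eqref{2.6}, the expected number of applications of rules 1 and 2 is $O(\cE/\si^2)$. Every visited tile that conflicts with no other visited tile causes such an application. Therefore
\begin{equation}\label{3.4}
\sum_i\mathbb P(i\text{ visited})-2\sum_{\{i,j\}\text{ conflicting}}\mathbb P(i,j\text{ visited})\lesssim\cE/\si^2 .
\end{equation}

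\emph{Step 3: conflicts are rare.} By Appendix \ref{sA}, $\mathbb P(i\text{ visited})\asymp y_i$. Fix $i$, and consider the tiles $j$ that conflict with $i$ and have $y_j\le y_i$. They satisfy $|n_i-n_j|\le2K/y_j$, so separation forces $|x_i-x_j|>\Lambda y_i$. The Markov property and \eqref{A.1}, applied to both possible orders of the visits, give
\[
\mathbb P(i,j\text{ visited})\lesssim y_i^2y_j/|x_i-x_j|^2 .
\]
Two such tiles $j,j'$ satisfy $|n_j-n_{j'}|\le4K/\min(y_j,y_{j'})$, so they too are separated in $x$. For $\Lambda\ge2$, the intervals $[x_j-y_j,x_j+y_j]$ are thus disjoint, and
\[
\sum_j\frac{y_j}{|x_i-x_j|^2}\lesssim\int_{|x-x_i|\ge(\Lambda-1)y_i}\frac{dx}{|x-x_i|^2}\lesssim\frac1{\Lambda y_i}.
\]
The second sum in \eqref{3.4} is therefore $O(\Lambda^{-1}\sum y_i)$. Taking $\Lambda$ large proves \eqref{3.1}.
\end{proof}

We next show that, for a fixed cut $n$, the Schur matrices vary little where $R_n$ is small.

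\begin{lemma}\label{l3.2}
Let $n\in\Z$, $\si>0$, $\tau\ge1$, and let $I\subset\R$ be a bounded interval. There is a set $X\subset I$ with $|X|\le Ce^{-c\tau}|I|$ that has the following property. Suppose that $x\in I\setminus X$, that $0<y'<y''\le|I|$, and that
\[
\Delta(x+iy)\subset\mathcal S:=\{w\in\cG:\|R_n(w)\|\le\si\},\qquad y'\le y\le y'' .
\]
Then $\|f_n(x+iy')-f_n(x+iy'')\|\lesssim\si+\tau\sqrt{\si\ve}$, and the same holds for $g_n$.
\end{lemma}

\begin{proof}
We treat $f_n$; the argument for $g_n$ is identical. Put $F=f_n'1_{\mathcal S}$ and $B=\sqrt{\si\ve}$. We first prove that, for every interval $Q$,
\begin{equation}\label{3.5}
\iint_{Q\times(0,|Q|)}\|F(w)\|^2\Im w\,dA(w)\lesssim B^2|Q| .
\end{equation}
By subdivision we may assume that $|Q|\le1/20$ and that the box meets $\mathcal S$. Let $z_Q$ be the point at height $2|Q|$ above the center of $Q$. The definition of $\cG$ and Harnack's inequality give $e(z_Q)\lesssim\ve^2$.

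Let $\psi=(\si^2+\|R_n\|_2^2)^{1/2}$, where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. Since $R_n$ is harmonic, $\nabla^2\psi\ge\si^2\psi^{-3}\|\nabla R_n\|_2^2$. By \eqref{2.3}, this is at least $c\si^{-1}\|F\|^2$. Green's formula and \eqref{2.8} give
\[
\frac1{2\pi}\iint_{D_+}\mathsf G(z_Q,w)\nabla^2\psi(w)\,dA(w)=\int\psi\,dh_{z_Q}-\psi(z_Q)\le\int\|R_n\|_2\,dh_{z_Q}\lesssim\ve .
\]
On the box, the Green function satisfies $\mathsf G(z_Q,w)\gtrsim\Im w/|Q|$. This proves \eqref{3.5}.

Choose a smooth radial function $\chi$ of integral one, supported in $|w|\le1/4$, and define
\[
u_t(x)=\partial_x\Big[t^{-1}\iint\chi\Big(\frac{x+it-w}t\Big)F(w)\,dA(w)\Big],\qquad U_y(x)=\int_y^{|I|}u_t(x)\,dt .
\]
Since $F$ is bounded, $U_0$ is well defined. If $\Delta(x+it)\subset\mathcal S$, the mean value property gives
\[
u_t(x)=tf_n''(x+it)=\frac d{dt}\big[f_n(x+it)-itf_n'(x+it)\big],
\]
and \eqref{2.3} gives $t\|f_n'(x+it)\|\lesssim\si$. It therefore suffices to bound $U_{y'}(x)-U_{y''}(x)$.

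By \eqref{3.5}, the bracket in the definition of $u_t$ is $O(B)$, while $\|u_t\|\lesssim B/t$ and $\|\partial_xu_t\|\lesssim B/t^2$. Let $Q\ni x$ be the dyadic subinterval of $I$ with $|Q|/2<y\le|Q|$. Using the first bound for $t\le|Q|$, the second for $y\le t\le|Q|$, and the third for $t\ge|Q|$, we get
\begin{equation}\label{3.6}
\Big\|U_y(x)-\frac1{|Q|}\int_QU_0\Big\|\lesssim B .
\end{equation}
Let $\widehat F(\xi,s)$ be the Fourier transform of $F(\cdot+is)$. For any $\ell>0$,
\[
\Big\|\int_0^\ell\widehat u_t(\xi)\,dt\Big\|\lesssim\int_0^\infty\min\Big(s|\xi|,\frac1{s|\xi|}\Big)\|\widehat F(\xi,s)\|\,ds
\lesssim\Big(\int_0^\infty\|\widehat F(\xi,s)\|^2s\,ds\Big)^{1/2}.
\]
On $Q$, the function $U_0-U_{|Q|}$ depends only on the restriction of $F$ to the box over $2Q$. We apply the last estimate to that restriction. Plancherel's theorem and \eqref{3.5} then give $\int_Q\|U_0-U_{|Q|}\|^2\lesssim B^2|Q|$. In view of \eqref{3.6}, $U_0$ has dyadic BMO norm $O(B)$ on $I$. The John--Nirenberg inequality \eqref{A.2} and \eqref{3.6} complete the proof.
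\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.5}]
Put $y_0=10^{-2}$ and $I_0=(-y_0,y_0)$.

\emph{The exceptional set.} First remove those $x\in I_0$ for which $e>\ve^2$ somewhere in the cone $|\Re w-x|\le\Im w\le1/10$. By Appendix \ref{sA} and \eqref{2.6}, they form a set of measure $O(\cE/\ve^2)$. For the remaining $x$, we have $\Delta(x+iy)\subset\cG$ whenever $0<y\le y_0$.

Next, for each $k\ge0$ and each $(x_i+iy_i,n_i)\in\cT_{k+1}$, remove the set $X$ of Lemma \ref{l3.2} belonging to
\[
n=n_i,\quad\si=C_3\si_k,\quad\tau=C_4(k+1),\quad I=\{x:|x-x_i|\le(2\Lambda+2)y_i\}.
\]
The constant $C_3$ is specified below. For $C_4$ large, \eqref{3.1} bounds the total measure of these sets by
\[
C\cE\ve^{-2}\sum_k4^ke^{-cC_4(k+1)}\lesssim\cE/\ve^2 .
\]

Fix a point $x$ that has not been removed. We will show that
\[
\mathsf m(y):=\sup_j\max\big(\|f_j(x+iy)\|,\|g_j(x+iy)\|\big)<M\ve,\qquad0\le y\le y_0,
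\]
where $M$ is a large constant and $\ve\le c_0/M$. Constants below do not depend on $M$.

By Hypothesis \ref{h2.1}\,$(iii)$, the supremum is a maximum over a fixed finite set of $j$, so $\mathsf m$ is continuous. By \eqref{2.6}, $\mathsf m(y_0)\lesssim\ve$. If the claim fails, there is a largest $y_*<y_0$ with $\mathsf m(y_*)=M\ve$. By \eqref{2.3}, \eqref{2.8}, and Harnack's inequality, every $f_j$ and $g_j$ varies by $O(\ve)$ on $\Delta(x+iy)$. For $y_*<y\le y_0$, they therefore have norm at most $2M\ve$ on that disc.

\emph{Sorting the heights.} Fix $N\in\Z$, and put
\[
\rho(y)=\max_{\Delta(x+iy)}\|R_N\|,\qquad t_k=\sup\{y\le y_0:\rho(y)>\si_k\},
\]
with $\sup\emptyset=0$. Then $0=t_0\le t_1\le\cdots$. Above $\lim t_k$ we have $\rho=0$, so $f_N(x+iy)$ is constant there. It remains to estimate its oscillation on each nonempty interval
\[
Y_k=(t_k,t_{k+1}]\cap(y_*,y_0].
\]
On $Y_k$ we have $\rho\le\si_k$.

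Put $t=t_{k+1}$. By continuity $\rho(t)\ge\si_{k+1}$, so $(w,N)$ is a tile of level $k+1$ for some $w\in\Delta(x+it)$. By \eqref{3.2}, there is $(x_i+iy_i,n)\in\cT_{k+1}$ with
\[
t\le4y_i,\qquad|x-x_i|\le(2\Lambda+2)y_i,\qquad|N-n|\le1/h,\quad\text{where }h=\frac t{16K_{k+1}} .
\]
Set $\eta=2^{-k}/M$ and $s=\eta h/2$.

On $Y_k\cap[s,t]$, we use the bound $\|f_N'(x+iy)\|\lesssim\si_k/y$ from \eqref{2.3}. The oscillation there is at most
\[
C\si_k\log(t/s)\lesssim\si_k(k+1+\log M).
\]

Suppose that $Y_k\cap(0,s]$ is nonempty. Then $h>y_*$, so Lemma \ref{l2.4} applies at $x+ih$ with $\la=M\ve$. It covers all points of the discs $\Delta(x+iy)$ with $y\in Y_k\cap(0,s]$. Since $\eta\la=2^{-k}\ve$, estimate \eqref{2.12} gives $\|R_n\|\le C_3\si_k$ on these discs. This fixes $C_3$, independently of $M$. Lemma \ref{l3.2} now bounds the oscillation of $f_n$ on $Y_k\cap(0,s]$ by $C(k+1)2^{-k/2}\ve$. By \eqref{2.13}, the same bound holds for $f_N$.

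\emph{Conclusion.} The same estimates hold for $g_N$. Summing over $k$ and letting $y\downarrow y_*$, we obtain
\[
M\ve=\mathsf m(y_*)\le C(1+\log M)\ve .
\]
This is false for large $M$, and the claim follows.

In particular $\|f_j(x)\|<M\ve$ for all $j$. By \eqref{2.10}, $\|b_\om d_\om^{-1}\|\le3M\ve$ at $x$ for every $\om$. Since $d_\om^*d_\om=I+b_\om^*b_\om$, we get $\|b_\om(x)\|\le4M\ve$ when $\ve$ is small. This proves \eqref{1.4} for small $\la$. The remaining $\la\le1$ follow by enlarging $C$.
\end{proof}

\section{Bounded Solutions in the Presence of Closed Channels}\label{s4}

We first put Theorem \ref{t1.5} in the form needed for the applications.

\begin{corollary}\label{c4.1}
Let $T,T_n,\Omega_n$, $n\ge n_0$, be $2r\times2r$ matrices, analytic in a disc about $E_0\in\R$, with $T_n$ invertible and
\[
\Omega_n(\bar z)^*=\Omega_n(z),\qquad T_n(\bar z)^*\Omega_{n+1}(z)T_n(z)=\Omega_n(z).
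\]
Suppose that $\sup_z(\|T_n-T\|+\|\Omega_n-J\|)$ is square summable, that $T$ is block diagonal, and that $-iT(E_0)^*JT'(E_0)>0$. Then, for a.e.\ $E$ near $E_0$, the norm of every nonzero solution of $Y_{n+1}=T_n(E)Y_n$ has a finite positive limit.
\end{corollary}

\begin{proof}
For large $n$, define $\Gamma_n=(J\Omega_n)^{1/2}$ by the binomial series. Then $\Gamma_n(\bar z)^*=J\Gamma_n(z)J$, so $\Gamma_n(\bar z)^*J\Gamma_n(z)=\Omega_n(z)$. On a smaller disc, and for large $n$, the matrices $G_n=\Gamma_{n+1}T_n\Gamma_n^{-1}$ satisfy the assumptions of Theorem \ref{t1.5} with $(v_n)\in\ell^2$.

Apply that theorem to the tail $n\ge p$, listed in reverse order and completed by the factors $\diag(e^{iz}I,e^{-iz}I)$. Then let $p\to\infty$. We find that, for a.e.\ $E$, the upper right block of $G_{q-1}\cdots G_p(E)$ tends to zero as $p\to\infty$, uniformly in $q>p$.

A $J$-unitary matrix and its inverse both have norm $\|b\|+(1+\|b\|^2)^{1/2}$. Hence $\log\|\Gamma_nY_n\|$ is a Cauchy sequence. Since $\Gamma_n\to I$, the corollary follows.
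\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
It suffices to work near a fixed real $E_0\notin\si(A)$. Put $P^\perp=I-P$, and define
\[
k=(z-A)^{1/2}\ \text{on }P\cH,\qquad B=(A-z)^{1/2}\ \text{on }P^\perp\cH .
\]
Choose $\delta>0$ and a disc about $E_0$ on which $\Re B\ge4\delta$ and $\|\Im k\|\le\delta$. Replace $V$ by zero on $(-\infty,t_1)$, where $t_1$ is a large integer, so that $\sup v_n$ is small.

We use the Lyapunov--Perron reduction. Let $\mathcal C(z)$ be the space of solutions on $\R$ at energy $z$ with $\|u(t)\|=O(e^{2\delta|t|})$. For any $n\in\Z$, its elements are exactly the functions of this growth that satisfy
\begin{align}
u(t)={}&\cos(k(t-n))\xi+k^{-1}\sin(k(t-n))\xi'+\int_n^tk^{-1}\sin(k(t-s))PV(s)u(s)\,ds\notag\\
&-\frac12\int_\R B^{-1}e^{-B|t-s|}P^\perp V(s)u(s)\,ds,\label{4.1}
\end{align}
where $\xi=Pu(n)$ and $\xi'=Pu'(n)$. This is checked one eigenvector of $A$ at a time.

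With respect to the norm $\sup_te^{-2\delta|t-n|}\|u(t)\|$, the integral operator in \eqref{4.1} has norm $O(\sup v_j)$. So each pair $(\xi,\xi')$ determines exactly one element of $\mathcal C(z)$, which depends analytically on $z$. We use the coordinates
\[
Y(t)=(Y^+,Y^-),\qquad Y^\pm=2^{-1/2}\big(k^{1/2}Pu(t)\mp ik^{-1/2}Pu'(t)\big).
\]
Equation \eqref{4.1} and its derivative give
\begin{gather}
Y(n+1)=T_n(z)Y(n),\qquad T_n=\diag(e^{ik},e^{-ik})+O(v_n),\notag\\
\|P^\perp u(t)\|+\|P^\perp u'(t)\|\le C\tilde v_n\|Y(n)\|,\qquad n\le t\le n+1,\label{4.2}
\end{gather}
where $\tilde v_n=\sum_je^{-2\delta|j-n|}v_j$ is square summable.

For $u\in\mathcal C(\bar z)$ and $w\in\mathcal C(z)$, the Wronskian $i(\langle u',w\rangle-\langle u,w'\rangle)$ is independent of $t$, as one sees by summing over the eigenvectors of $A$. The inner product here is linear in its second argument. In the coordinates $Y(n)$, the $P$-part of the Wronskian has matrix $J$. By \eqref{4.2}, the full Wronskian has matrix $\Omega_n(z)=J+O(\tilde v_n^2)$.

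Since $k'(E_0)>0$, Corollary \ref{c4.1} applies. For a.e.\ $E$ near $E_0$, the norm $\|Y(n)\|$ has a finite positive limit for every nonzero $u\in\mathcal C(E)$. On $[n,n+1]$ we have $\|Y(t)\|=(1+O(v_n))\|Y(n)\|$, and $\|Y(t)\|^2$ is the expression in $(i)$. Together with \eqref{4.2}, this proves $(i)$ for $u\in\mathcal C(E)$. If $P=0$, then $\mathcal C(E)=\{0\}$ and this step is not needed.

Now let $u$ be any subexponential solution on a half-line. Take a smooth function $\chi$ that equals one near $+\infty$ and is supported where $u$ is defined and $t>t_1$. Then
\[
(\chi u)''=(A+V-E)\chi u+F,
\]
with $F$ continuous and compactly supported. The equation
\[
w(t)=-\int_t^\infty k^{-1}\sin(k(t-s))P(Vw+F)(s)\,ds-\frac12\int_\R B^{-1}e^{-B|t-s|}P^\perp(Vw+F)(s)\,ds
\]
is solvable by contraction in the norm $\sup_te^{2\delta t}\|w(t)\|$. The solution $w$ and its derivative decay exponentially at $+\infty$, and $\chi u-w\in\mathcal C(E)$. Thus $u$ differs from an element of $\mathcal C(E)$ by an exponentially decaying solution. This proves $(i)$ and $(ii)$.
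\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.3}]
The vector $(u_n,A_{n-1}^*u_{n-1})$ is propagated by the matrix $S_n$ below. We also fix a Hermitian form $\Omega$:
\[
S_n(z)=\begin{pmatrix}A_n^{-1}(z-B_n)&-A_n^{-1}\\A_n^*&0\end{pmatrix},\qquad
\Omega=\begin{pmatrix}0&-iI\\iI&0\end{pmatrix}.
\]
One has $S_n(\bar z)^*\Omega S_n(z)=\Omega$ and $\Omega-S_n^*\Omega S_n=2y\diag(I,0)$.

We may assume that the period is at least two. Let $M_n(z)$ be the transfer matrix over the $n$th period, and let $M(z)$ be the periodic monodromy matrix. On compact sets, $\sup_z\|M_n-M\|$ is square summable. Moreover,
\begin{equation}\label{4.3}
\Omega-M^*\Omega M>0\quad\text{for }y>0 .
\end{equation}

\emph{The periodic equation.} Apart from finitely many real $E_0$, the distinct eigenvalues $\mu_j(z)$ of $M(z)$ and their Riesz projections are analytic near $E_0$, and the eigenvalues do not collide there \cite[Sect.~II.1]{Ka66}. Fix such an $E_0$.

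Suppose $|\mu_j(E_0)|=1$. The spectrum is symmetric under $\mu(z)\mapsto1/\overline{\mu(\bar z)}$, so $|\mu_j|=1$ on the real axis near $E_0$. By \eqref{4.3}, $|\mu_j|\ne1$ for $y>0$. Consider the case $|\mu_j|<1$ for $y>0$. On the corresponding spectral subspace,
\[
Y^*\Omega Y=\sum_{\ell\ge0}(M^\ell Y)^*(\Omega-M^*\Omega M)M^\ell Y\ge0 .
\]
By continuity, $\Omega$ is nonnegative on this subspace for real $z$ too. For real $z$ the subspace is $\Omega$-orthogonal to all the other spectral subspaces, so $\Omega$ is positive definite on it. Hence $M$ acts there as the scalar $\mu_j$. Hopf's lemma applied to $\log|\mu_j|$ gives $-i\overline{\mu_j}\mu_j'>0$ at $E_0$.

If instead $|\mu_j|>1$ for $y>0$, the same argument with $M^{-1}$ shows that $\Omega$ is negative definite on the subspace and that $-i\overline{\mu_j}\mu_j'<0$.

At $E_0$, the stable and unstable subspaces have equal dimension, they are $\Omega$-isotropic, and $\Omega$ is nondegenerate on their sum. So the center subspace has signature $(r,r)$. Choose an analytic basis for each center eigenspace, and normalize it by the inverse square root of its Gram matrix, taken with the appropriate sign. This gives an analytic $2m\times2r$ matrix $L$ with
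\[
L(\bar z)^*\Omega L(z)=J,\qquad ML=LT,\qquad T\text{ diagonal},\qquad-iT^*JT'(E_0)>0 .
\]

\emph{The perturbed equation.} Replace $M_n$ by $M$ for $n<n_1$, where $n_1$ is large. Take one of the stable, center, and unstable subspaces, and use the sum of the other two as its complement. In a corresponding analytic frame,
\[
M_n=\begin{pmatrix}F+p_n&q_n\\s_n&F'+t_n\end{pmatrix},
\]
where $p,q,s,t$ are small in $\ell^2(\Z)$. On a small closed disc about $E_0$, no eigenvalue of $F$ has the same modulus as an eigenvalue of $F'$. The graphs of matrices $X_n$ form an invariant family exactly when
\[
X_{n+1}F-F'X_n=s_n+t_nX_n-X_{n+1}(p_n+q_nX_n).
\]
The operator on the left has the invertible symbol $X\mapsto e^{i\theta}XF-F'X$, so it is invertible on $\ell^2(\Z)$. The contraction principle gives a small solution $X(z)\in\ell^2$, analytic in $z$. By the mean value property, $\sup_z\|X_n(z)\|$ is square summable when the supremum is taken over a smaller disc.

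We thus obtain three complementary invariant families. On the stable and unstable families, the induced matrices converge to the corresponding blocks of $M$. This gives exponential decay and exponential growth, respectively.

The center family has bases $L_n$, with $M_nL_n=L_{n+1}T_n$, such that $\sup_z(\|L_n-L\|+\|T_n-T\|)$ is square summable. Corollary \ref{c4.1} applies with $\Omega_n=L_n(\bar z)^*\Omega L_n(z)$. Since all $S_n^{\pm1}$ are uniformly bounded near $E_0$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.4}]
We use three standard facts from \cite{DGK78}, \cite{DPS08}. Let $\alpha_n$ be the Verblunsky coefficients, and put $\rho_n=(I-\alpha_n^*\alpha_n)^{1/2}$ and $\tilde\rho_n=(I-\alpha_n\alpha_n^*)^{1/2}$.

First, let $\psi_n$ be the reversed right orthonormal polynomials. Then the matrix $Y_n=e^{-inx/2}\binom{\varphi_n}{\psi_n}(e^{ix})$ satisfies $Y_0=\binom II$ and
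\[
Y_{n+1}=\begin{pmatrix}\rho_n^{-1}&-\rho_n^{-1}\alpha_n^*\\-\tilde\rho_n^{-1}\alpha_n&\tilde\rho_n^{-1}\end{pmatrix}
\begin{pmatrix}e^{ix/2}I&0\\0&e^{-ix/2}I\end{pmatrix}Y_n .
\]
Second, the weights $W_n=(\varphi_n^*\varphi_n)^{-1}$ have mass $I$ and Verblunsky coefficients $\alpha_0,\dots,\alpha_{n-1},0,\dots$, and they converge weakly to $\mu$. Third, Szeg\H{o}'s formula states that
\[
\int\log\det W\,\frac{d\theta}{2\pi}=\sum_n\log\det(I-\alpha_n^*\alpha_n).
\]

By the third fact, $\alpha\in\ell^2$. So Corollary \ref{c4.1} applies near every real $x$, with $\Omega_n=J$. By polarization, $Y_n^*Y_n$ converges a.e.\ to a positive definite matrix. Since $Y_n^*JY_n=0$, we have $Y_n^*Y_n=2\varphi_n^*\varphi_n$. Hence $W_n$ converges a.e.\ to some $W_\infty>0$.

Fatou's lemma and weak convergence give $W_\infty\le W$ a.e. The $W_n$ are bounded in $L^1$, so the positive parts of $\log\det W_n$ are uniformly integrable. Therefore
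\[
\int\log\det W_\infty\ge\lim_n\int\log\det W_n=\int\log\det W .
\]
It follows that $W_\infty=W$ a.e.
\end{proof}

\appendix
\section{Harmonic Functions in the Half-Disc}\label{sA}

The following facts are classical; see, for instance, \cite{Ga81} for the maximal and BMO inequalities. Those concerning $D_+$ follow from their counterparts in a disc or half-plane by reflection or conformal mapping.

For $z\in D_+$ with $|z|\le1/2$, the density of $h_z$ on the semicircle is $O(\Im w)$.

The Green function of $D_+$ satisfies
\[
\mathsf G(z,w)\le\log\frac{|z-\bar w|}{|z-w|}\le\frac{2\Im z\,\Im w}{|z-w|^2}.
\]
For $w\in\cR$ one has $\mathsf G(i/2,w)\asymp\Im w$, and $\mathsf G(\cdot,w)\asymp1$ on $\partial\Delta(w)$. By the maximum principle, Brownian motion killed on $\partial D_+$ therefore satisfies
\begin{equation}\label{A.1}
\mathbb P_{i/2}\big(\text{hit }\Delta(w)\big)\asymp\Im w,\qquad
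\mathbb P_z\big(\text{hit }\Delta(w)\big)\lesssim\frac{\Im z\,\Im w}{|z-w|^2}.
\end{equation}
The lower bound for $\mathsf G(z_Q,\cdot)$ used in Lemma \ref{l3.2} follows by comparison with the half-disc of radius $4|Q|$ about the center of $Q$, together with scaling.

Let $u\ge0$ be harmonic in $D_+$. The set of $x$ with $|x|\le10^{-2}$ for which $u>\la$ somewhere in the cone $|\Re w-x|\le\Im w\le1/10$ has measure $O(u(i/2)/\la)$.

Finally, suppose that $U$ has dyadic BMO norm at most $B$ on $I$, and let $\langle U\rangle_Q$ denote its mean over $Q$. The John--Nirenberg inequality, applied to each matrix entry, gives
\begin{equation}\label{A.2}
\Big|\Big\{x\in I:\sup_{Q\ni x}\|\langle U\rangle_Q-\langle U\rangle_I\|>\tau B\Big\}\Big|\le Ce^{-c\tau}|I|,
\end{equation}
where $Q$ runs over the dyadic subintervals of $I$.

\end{document}
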